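# The size of negative truncations to $L(1,\chi)$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The series $\sum\chi(n)/n$ has a positive sum for every quadratic character $\chi$, but its truncations can be negative. This is because $\chi$ may imitate the Liouville function $\lambda$ for as long as we please, and Haselgrove [4] showed that $\sum_{n\le n_0}\lambda(n)/n<0$ for some $n_0$ (the least such $n_0$ was found in [1]). In this paper we determine, to within a power of $\log\log x$, how negative a truncation at $x$ can be.

Following Granville and Soundararajan [2], write $\mathcal F$, $\mathcal F_0$, $\mathcal F_1$ for the sets of completely multiplicative functions with values in $[-1,1]$, $\{0,\pm1\}$, $\{\pm1\}$. Let $\delta(x)\le\delta_0(x)\le\delta_1(x)$ be the corresponding minima of $\sum_{n\le x}f(n)/n$. By quadratic reciprocity, $\delta_0(x)$ is also the minimum over quadratic characters. It was shown in [2] that
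$$-(\log\log x)^{-3/5}\le\delta(x)\le\delta_1(x)\le -c/\log x$$
for large $x$. Kerr and Klurman [5] replaced $3/5$ by $1-o(1)$, and Klurman and Mangerel [6] proved that $\delta(x)\ge-C(\log x)^{-1+2/\pi}$. Throughout we put $\ell=\log\log x$. For those $f\in\mathcal F_1$ which equal $1$ at sufficiently many primes exceeding a fixed power of $x$, the lower bound $-\exp(O(\ell^{2/3}(\log\ell)^{1/3}))/\log x$ is also proved in [6].

Let $\mathcal L$ be the set of $f\in\mathcal F$ with $f(p)=-1$ for all but finitely many $p$. For $f\in\mathcal L$ put
$$W_f(t)=C_f\,\frac{\zeta(2+2it)}{it\,\zeta(1+it)}\prod_p\frac{1+p^{-1-it}}{1-f(p)p^{-1-it}},$$
where $C_f$ is chosen so that $W_f(0)=1$. Given $t>0$ and an interval $I$ with $0\in I\subset[-\pi,\pi]$, consider the real trigonometric polynomial
$$\sum_{|k|\le\log\ell}W_f(kt)\exp\Big(ik\theta+\frac\ell\pi\int_I(e^{-ik\phi}-1)\,d\phi\Big).\tag{1.1}$$
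Let $m(\ell)$ be the supremum of $\ell|I|/\pi$ over all $f,t,I$ for which (1.1) takes a negative value. Define $m_1(\ell)$ in the same way, allowing only $f=\lambda$. Thus $m_1(\ell)$ is given by an extremal problem in three real parameters.

**Theorem 1.** *For large $x$ we have*
$$\delta(x)=-\frac{e^{m(\ell)}}{\log x}\,\ell^{O(1)},\qquad\text{and}\qquad \delta_i(x)=-\frac{e^{m_1(\ell)}}{\log x}\,\ell^{O(1)}\quad(i=0,1).$$

In particular $\delta_0(x)$ and $\delta_1(x)$ agree to within a power of $\log\log x$. To estimate $m(\ell)$, define for $\tau>0$
$$\Theta_{f,t}(\tau,\theta)=\sum_{k\in\mathbb Z}W_f(kt)e^{ik\theta-k^2\tau},\qquad E(\tau)=\inf_{f,t,\theta}\Theta_{f,t}(\tau,\theta).$$
We shall see that $E$ has a unique zero $\tau_*>0$. Put $\kappa=(24\tau_*/\pi^2)^{1/3}$, and define $\kappa_1\in(0,\kappa]$ in the same way, allowing only $f=\lambda$.

**Theorem 2.** *We have $m(\ell)=\kappa\ell^{2/3}+O(\ell^{1/3})$. If the zero of $E$ is simple, in the sense that $|E(\tau)|\gg|\tau-\tau_*|$ near $\tau_*$, then $m(\ell)=\kappa\ell^{2/3}+O(1)$. The corresponding statements hold for $m_1$ and $\kappa_1$.*

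Hence, unconditionally,
$$\delta(x)=-\frac{1}{\log x}\exp\Big(\kappa(\log\log x)^{2/3}+O\big((\log\log x)^{1/3}\big)\Big),$$
and likewise for $\delta_0$ and $\delta_1$ with $\kappa_1$ in place of $\kappa$.

The nature of the optimal functions was also asked for in [2]. Write $|\phi|_{\mathbb T}$ for the distance from $\phi$ to $2\pi\mathbb Z$.

**Theorem 3.** *Suppose that $f=f_x\in\mathcal F$ satisfies $\sum_{n\le x}f(n)/n\le-\exp((\kappa-o(1))\ell^{2/3})/\log x$. Then there are $t\asymp1$ and $X$, with $\log\log X\sim\ell$, such that*
$$\sum_{p\le X}\frac{|f(p)-g(p)|}p=o(\ell^{2/3}),$$
*where $g(p)=1$ if $|t\log p|_{\mathbb T}\le\frac\pi2\kappa\ell^{-1/3}$, and $g(p)=-1$ otherwise. The same holds for $f\in\mathcal F_0$ with $\kappa_1$ in place of $\kappa$.*

We do not obtain an asymptotic formula, and we do not settle the expectation in [2] that $\delta(x)\sim\delta_1(x)$. By our results this would require $\kappa=\kappa_1$. We have not computed these constants, nor verified that the zero of $E$ is simple.

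Our construction ends, as in [2], by choosing signs at the largest primes. Functions defined by the position of $t\log p$ on the circle, and a reduction to a logarithmic average akin to Lemma 2.1, appear in [6]. We also use Cramér's exponential tilting, the Kolmogorov–Rogozin device of splitting a distribution into two-point distributions, and Halász's method [3] of counting large Fourier coefficients by means of sumsets.

## 2. Preliminaries

Put $L=\log x$, $\epsilon=\ell^{-1/3}$ and $z=\exp(\ell^3)$. We prove the assertions with and without subscripts together. For the former, read $\{\lambda\}$ for $\mathcal L$, and $m_1,\kappa_1$ for $m,\kappa$.

We write $\|\cdot\|$ for the $L^1$ or total variation norm and $\langle u\rangle$ for the unit mass at $u$. Also $\hat\mu(t)=\int e^{-itu}d\mu(u)$ and $e^{*\mu}=\sum_{n\ge0}\mu^{*n}/n!$. Put $G^-=\max(0,-G)$ and $N(G)=\int G^-$. Then $N$ is subadditive, and $N(G*\nu)\le\|\nu\|N(G)$ for every positive measure $\nu$.

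Let $G_f(v)=\sum_{n\le e^v}f(n)/n$. The prime number theorem gives $G_\lambda(v)\ll e^{-c\sqrt v}$. We have $G_f=G_\lambda*\nu_f$, where
$$\nu_f=\sum_d\frac{h(d)}d\langle\log d\rangle,$$
and $h$ is multiplicative with $h(p^k)=(1+f(p))f(p)^{k-1}$. The factor of $\nu_f$ at $p$ has negative part $O(p^{-2})$, and $\nu_f$ is positive if $f\in\mathcal F_0$.

For $f\in\mathcal L$ put $K_f=G_f/\int G_f$. Then, uniformly in $f$,
$$\hat K_f=W_f,\qquad\|K_f\|\ll1,\qquad W_f(t)\ll\frac{\log(2+|t|)}{1+|t|}.\tag{2.1}$$
Let $f_w$ agree with $f$ at the primes up to $w$, and with $\lambda$ at the others. Then
$$K_f=K_{f_w}*\nu,\quad\text{where }\nu\text{ has integral }1\text{ and negative part }O(1/w).\tag{2.2}$$
We have $1\le\int G_{f_z}\ll\ell^6$.

Call a positive measure $\mu$ *admissible* if it is supported in $[\ell^3,L]$ and $d\mu\le2\,du/u$. Then $e^{\|\mu\|}\le L^2$. If an admissible $\mu$ is supported in $[0,U]$, then Rankin's trick gives
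$$\int_{\ell^5}^\infty|K_{f_z}|\ll L^{-200},\qquad e^{*\mu}\big([\ell^2U,\infty)\big)\ll L^{-200}.\tag{2.3}$$

**Lemma 2.1.** *For $f\in\mathcal F$ we have $(L-\gamma)G_f(L)\ge-2\int_0^LG_f^--O(1)$.*

*Proof.* Let $A(v)=\sum_{n\le e^v}a(n)/n$ with $|a(n)|\le1$. Since $\sum_{d\le y}\Lambda(d)/d=\log y-\gamma+O(e^{-c\sqrt{\log y}})$, we have
$$\sum_d\frac{\Lambda(d)}dA(L-\log d)=\int_0^LA-\gamma A(L)+O(1).\tag{2.4}$$
Now
$$LG_f(L)=\sum_d\frac{\Lambda(d)f(d)}dG_f(L-\log d)+\int_0^LG_f.$$
So (2.4) with $A=G_f$ gives
$$(L-\gamma)G_f(L)=\sum_d\frac{\Lambda(d)(1+f(d))}dG_f(L-\log d)+O(1).$$
Use $0\le1+f(d)\le2$, and apply (2.4) with $A=G_f^-$. ∎

Cut $[\ell^3,L]$ into intervals $J$ of length $\asymp L^{-10}$. Say that an admissible $\mu$ *represents* $f$ if
$$\sum_J\Big|\mu(J)-\sum_{\log p\in J}\frac{1+f(p)}p\Big|\ll L^{-9}.$$
By the prime number theorem every $f\in\mathcal F$ is represented by some $\mu$.

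**Lemma 2.2.** *If $\mu$ represents $f$ then $\|G_{f_x}-G_{f_z}*e^{*\mu}\|\ll1/L$.*

*Proof.* Let $\mu'=\sum_{z<p\le x}\frac{1+f(p)}p\langle\log p\rangle$. The factor of $\nu_f$ coming from these primes differs from $e^{*\mu'}$ by $O(L^2/z)$ in norm. Next, $G_{f_z}$ has variation $O(\ell^5)$ on $[0,2\ell^5]$, so (2.3) yields $\|G_{f_z}*(\mu-\mu')\|\ll L^{-8}$. Finally, $e^{*\mu}-e^{*\mu'}$ is the convolution of $\mu-\mu'$ with $\int_0^1e^{*(s\mu+(1-s)\mu')}ds$, which has norm $O(L^2)$. ∎

## 3. A problem on the circle

Increasing $\tau$ convolves $\Theta$ with the heat kernel of the circle, which is strictly positive. Since $\Theta$ has mean $1$ and $E<1$, it follows that $E$ is strictly increasing. By (2.1), $E$ is continuous and tends to $1$.

Further, $\Theta_{\lambda,t}$ is the heat flow of $\frac{2\pi}t\sum_jK_\lambda((\theta+2\pi j)/t)$. For small $t$ this function is negative on an interval, by Haselgrove's theorem. Hence $E(\tau)<0$ for small $\tau$, and $\tau_*$ exists.

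We also have
$$\Theta_{f,t}(\tau,\theta)\gg1\quad\text{if }\tau\ge\tau_*/2\text{ and }t\text{ is sufficiently small or sufficiently large.}\tag{3.1}$$
For large $t$ this follows from (2.1). For small $t$, use (2.2) with $w$ a large constant. As $t\to0$, $\Theta_{f_w,t}$ tends to the heat kernel, uniformly in $f$.

For a positive measure $\omega$ on the circle $[-\pi,\pi)$, let $\Phi_\omega$ be (1.1) with $d\omega$ in place of $\frac\ell\pi1_I\,d\phi$. With the probability measure $\Pi_\omega=e^{-\|\omega\|}e^{*\omega}$ we have $\Phi_{\omega+\omega'}=\Phi_\omega*\Pi_{\omega'}$. Thus *deleting part of $\omega$ cannot increase $\min\Phi_\omega$*. If $\omega$ has density at most $y/\pi$ then
$$\frac12\int\phi^2d\omega\ge\frac{\pi^2\|\omega\|^3}{24y^2}.\tag{3.2}$$
Put $a=\pi\kappa/2$, and let $\omega_*$ have density $\ell/\pi$ on $[-a\epsilon,a\epsilon]$. Then $\|\omega_*\|=\kappa\ell^{2/3}$ and $\frac12\int\phi^2d\omega_*=\tau_*$.

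**Lemma 3.1.** *For each small $\eta>0$ there is $\eta'\in(0,1)$ with the following property. Suppose that $\omega$ has density at most $y/\pi$, where $y\le\ell$, and that*
$$\|\omega\|\ge(\kappa-\eta)\ell^{2/3},\qquad\int(1-\cos\phi)\,d\omega\le B,\qquad\min\Phi_\omega\le\eta'.$$
*If $\ell$ is large in terms of $\eta$ and $B$, then $t\asymp1$, $y\ge\ell/2$ and $\|\omega-\omega_*\|\ll\sqrt\eta\,\ell^{2/3}$, with absolute implied constants.*

*Proof.* Restricting $\omega$ to $|\phi|\le\sqrt\epsilon$ gives a measure $\omega'$, at the loss of mass $O(B/\epsilon)$. Put $\tau=\frac12\int\phi^2d\omega'$. Then $\tau\ge\tau_*/2$ by (3.2), and a translate of $\Phi_{\omega'}$ equals $\Theta(\tau,\cdot)+o(1)$. If $\eta'$ is small enough, we deduce that $\tau\le\tau_*+\eta$, and from (3.1) that $t\asymp1$. Now (3.2) gives $y\ge\ell/2$. Finally
$$\int|\phi^2-a^2\epsilon^2|\,d|\omega'-\omega_*|=\int(\phi^2-a^2\epsilon^2)\,d(\omega'-\omega_*)\ll\eta.$$
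The last claim follows on treating separately the $\phi$ within $\sqrt\eta\,\epsilon$ of $\pm a\epsilon$. ∎

Fix $\eta_0$ so small that $\eta=\eta_0$ gives $\|\omega-\omega_*\|\le\frac1{20}\kappa\ell^{2/3}$.

Let $\mathcal A$ be the class of real functions $\sum c_ke^{ik\theta}$ with $c_0=1$ and $|c_k|\le C_0e^{-\tau_*k^2/16}$, where $C_0=\sup\|K_f\|$. It is closed under convolution with probability measures. By (3.2), $\Phi_\omega\in\mathcal A$ whenever $\omega$ has density at most $\ell/\pi$ and has mass at least $\frac12\kappa\ell^{2/3}$ in $|\phi|\le1/\log\ell$.

Functions in $\mathcal A$ may have multiple zeros, and we control these by an inequality of Remez type.

**Lemma 3.2.** *There are an integer $D\ge1$ and $r_0\in(0,1)$ such that the following holds. Let $\Psi\in\mathcal A$, and let $\theta_0,\dots,\theta_D$ be a monotone sequence whose successive gaps satisfy $r\le d_1\le\dots\le d_D\le r_0$. Put $M=\max|\Psi(\theta_i)|$. Then $M\gg r^D$, and for all real $w$*
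$$\Psi(\theta_0+w)-\Psi(\theta_0)\ll M\frac{|w|}r\Big(1+\frac{|w|}r\Big)^D.$$

*Proof.* The class $\mathcal A$ is compact in $C^\infty$ and consists of non-zero analytic functions. So for some $D$ we have $\max_{j\le D}|\Psi^{(j)}(\theta)|\gg1$ uniformly. If $r_0$ is small, one of the divided differences $\Psi[\theta_0,\dots,\theta_j]$ with $j\le D$ therefore has size $\gg1$.

Since $|\theta_i-\theta_k|\ge d_{\max(i,k)}$ for $i\ne k$, we have $\Psi[\theta_0,\dots,\theta_j]\ll M/(d_1\cdots d_j)$. Hence $M\gg d_1\cdots d_D$. The second claim now follows from Newton's interpolation formula with remainder, as $|\theta_0+w-\theta_k|\ll d_k(1+|w|/r)$ for $k\ge1$. ∎

A *step of size $r$* is a measure $\frac12(\langle0\rangle+\langle r\rangle)$, taken up to translation.

**Lemma 3.3.** *There is $c_0>0$ with the following property. Let $\beta$ be a convolution of $2D$ steps with sizes in $[r,r_0]$, and let $\nu$ be a probability measure on $\mathbb R$ with*
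$$\int\frac{|w|}r\Big(1+\frac{|w|}r\Big)^Dd\nu(w)\le c_0.$$
*If $\Psi\in\mathcal A$ and $\Psi*\nu\ge0$ everywhere, then $\Psi*\beta\ge c_0r^D$ everywhere.*

*Proof.* The value $\Psi*\beta(\theta)$ is the average of $\Psi$ over $2^{2D}$ points, the vertices of a cube. Let $M$ be the maximum of $|\Psi|$ at these points. Starting from any vertex $\theta_0$, at least $D$ of the steps lead in the same direction. Take $D$ of them in increasing order of size.

Lemma 3.2 then gives $M\gg r^D$ and $\Psi(\theta_0)\ge\Psi*\nu(\theta_0)-O(c_0M)$. For small $c_0$ this shows that $\Psi\ge-2^{-2D-1}M$ at every vertex. So $\Psi=M$ at some vertex, and the average is at least $2^{-2D-1}M$. ∎

If $\|\omega\|=1$ then $\Pi_\omega\ge\frac2e\int\frac12(\langle0\rangle+\langle\phi\rangle)\,d\omega(\phi)$. Splitting a general $\omega$ into portions of mass $1$, we obtain the following.

**(3.3)** *The measure $\Pi_\omega$ is a mixture of measures $\beta*\langle u\rangle$. Here $\beta$ is a convolution of steps of sizes $|\phi|$, with $\phi$ in the support of $\omega$. The number of steps is binomial with parameters $\lfloor\|\omega\|\rfloor$ and $2/e$.*

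Now let $b$ be fixed, and let $\omega$ have density $\frac\ell\pi\chi(\phi/\epsilon)$, where $0\le\chi\le1_{[-b,b]}$. Put $s_j=s_j(\chi)=\frac1\pi\int s^j\chi(s)\,ds$. Then $\|\omega\|=s_0\ell^{2/3}$, and a translate of $\Phi_\omega$ has coefficients
$$W_f(kt)\exp\Big(-\frac{s_2}2k^2+\sum_{j\ge3}\epsilon^{j-2}s_j\frac{(-ik)^j}{j!}\Big).\tag{3.4}$$

**Lemma 3.4.** *Let $\Psi=\sum c_ke^{ik\theta}\in\mathcal A$ be non-negative, and let $\epsilon^2\le\Delta\le r_0^2$. Let $\gamma_j=O(b^j\epsilon^{j-2})$ be real for $j\ge3$, with $|\gamma_j|\le c\Delta^{j/2}$ for $j\le3D+3$. If the constant $c$ is small enough, then*
$$\sum_{|k|\le\log\ell}c_k\exp\Big(ik\theta-\Delta k^2+\sum_{j\ge3}\gamma_j\frac{(-ik)^j}{j!}\Big)\gg\Delta^{D/2}.$$

*Proof.* Let $\Psi_\Delta=\sum c_ke^{ik\theta-\Delta k^2}$, which is a Gaussian average of $\Psi$, and put $r=\sqrt\Delta$. Apply Lemma 3.2 at the points $\theta+(s+i)r$ and integrate over $0\le s\le1$. This gives
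$$\Psi_\Delta(\theta)\gg r^D,\qquad\Psi(\theta+w)\ll(1+|w|/r)^{D+1}\Psi_\Delta(\theta).$$
Differentiating the Gaussian, we get $\Psi_\Delta^{(j)}\ll_jr^{-j}\Psi_\Delta$.

Write the exponential of the sum over $j$ as $1+\sum_{j\ge3}a_j(ik)^j$. It is bounded for complex $|k|\le\epsilon^{-1/3}$, so $a_j\ll\epsilon^{j/3}$. Also $a_j\ll cr^j$ for $j\le3D+3$. Our sum is therefore
$$\Psi_\Delta+\sum_{j=3}^{3D+3}a_j\Psi_\Delta^{(j)}+O(\epsilon^{D+1})\ge\tfrac12\Psi_\Delta-O(\epsilon^{D+1}).\qquad∎$$

*Proof of Theorem 2.* Let $\chi$ be the indicator of an interval containing $0$, with centre $s$ and length $\asymp1$. Put $\tau_0=\pi^2s_0^3/24$. Then $s_2/2=\tau_0+s_0s^2/2$ and $s_3\ll|s|$. Let $C$ be a large constant.

Suppose that $\tau_0=\tau_*+C\epsilon$, and put $\Delta=\min(s_2/2-\tau_*,r_0^2)$. Then $\Delta\gg C\epsilon+s^2$. Lemma 3.4 applies to $\Psi=\Theta(s_2/2-\Delta,\cdot)$ with $\gamma_j=\epsilon^{j-2}s_j$, and shows that $\Phi_\omega>0$. The same then holds for every longer interval containing $0$.

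Suppose instead that $s=0$ and $\tau_0=\tau_*-C\epsilon$. Choose $f,t$ so that $\Theta(\tau_*-C\epsilon/2,\cdot)$ takes a negative value. If $\Phi_\omega\ge0$, then Lemma 3.4 with $\Delta=C\epsilon/2$ and $\gamma_j=-\epsilon^{j-2}s_j$ would contradict this choice, since the terms of $\Theta$ with $|k|>\log\ell$ are negligible. This proves the first assertion.

For the second, (3.4) shows that a translate of $\Phi_\omega$ is $\Theta(s_2/2,\cdot)+O(\epsilon|s|+\epsilon^2)$. If the zero of $E$ is simple, this is positive when $\tau_0=\tau_*+C\epsilon^2$. It takes a negative value for some $f,t$ when $s=0$ and $\tau_0=\tau_*-C\epsilon^2$. ∎

**Lemma 3.5.** *If $\omega$ is as in (3.4) and $\min\Phi_\omega<0$, then $\|\omega\|\le m(\ell)+O(1)$.*

*Proof.* We may suppose that $\|\omega\|\ge m(\ell)$. By Theorem 2 and Lemma 3.1, $\|\chi-1_{[-a,a]}\|=o(1)$. Let $\chi_0$ be the indicator of the interval $[u_1,u_2]$ having the same $s_0$ and $s_1$ as $\chi$. Then
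$$e_0:=s_2(\chi)-s_2(\chi_0)=\frac1\pi\int|\chi-\chi_0|\,|(s-u_1)(s-u_2)|\,ds=o(1).$$
Subtracting from $s^j$ its linear interpolant at $u_1,u_2$ shows that $s_j(\chi)-s_j(\chi_0)\ll_je_0$.

Shorten the interval by $C\epsilon^2$ at one end, to obtain $\chi_1$; the new interval still contains $0$. We have
$$2\Delta:=s_2(\chi)-s_2(\chi_1)\asymp e_0+C\epsilon^2,\qquad\gamma_j:=\epsilon^{j-2}(s_j(\chi)-s_j(\chi_1))\ll_j\epsilon^{j-2}\Delta.$$
If $C$ is large and the polynomial belonging to $\chi_1$ were non-negative, Lemma 3.4 would give $\Phi_\omega>0$. So that polynomial takes a negative value, and $m(\ell)\ge\|\omega\|-C$. ∎

Fix a power of two $r_1\le\frac12$ such that $tr_1\le r_0$ for all $t$ permitted by Lemma 3.1. From now on $\beta$ denotes a convolution of steps on $\mathbb R$ with sizes $r\in[r_1\epsilon/2,r_1]$, and $\beta_t$ denotes its image on the circle under $u\mapsto tu$. With $c_1>0$ a small constant, put
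$$P(\beta)=\sum_{\text{steps}}\min(c_1r/\epsilon,\,2\log\ell).$$

**Proposition 3.6.** *Suppose that $\omega$ satisfies the hypotheses of Lemma 3.1 with $\eta=\eta_0$ and $B\ll1$, and that $\min\Phi_\omega*\beta_t\le\ell^{-D}$. Then*
$$\|\omega\|+P(\beta)+c_1\epsilon(\ell-y)\le m(\ell)+O(\log\ell).$$

*Proof.* Put $b_0=3\pi\kappa$. Let $b$ be a large constant and $b_1$ a small one. Delete the part of $\omega$ on $|\phi|>r_0$, which has mass $O(1)$. Let $\omega_1$ be the part on $b\epsilon<|\phi|\le r_0$, with mass $M_1$; if $M_1\le C\log\ell$, delete it too and put $M_1=0$.

Put $M_2=b_1\epsilon(\ell-y)/\pi$. Take a portion $\omega_2$ of $\omega$, of mass $M_2+C\log\ell$, from $a\epsilon/2\le|\phi|\le a\epsilon$; this is possible by Lemma 3.1. What remains is a measure $\omega_0$ on $[-b\epsilon,b\epsilon]$ of mass at least $\frac12\kappa\ell^{2/3}$.

Apply (3.3) to $\omega_1$ and $\omega_2$. If $C$ is large then, outside probability $O(\ell^{-D})$, each yields at least half as many steps as its mass. Hence for some such choice of steps, the convolution of $\Phi_{\omega_0}$ with these steps and with $\beta_t$ has minimum at most $O(\ell^{-D})$. By Lemma 3.3 with $\nu=\langle0\rangle$, removing $2D$ of the steps from $\omega_2$ leaves a function which takes a negative value.

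Lemma 3.3 now lets us replace a group of $2D$ steps by a factor $\Pi_{\omega'}$, while retaining a negative value. The replacement adds $\omega'$ to the measure. It is permitted when $\Pi_{\omega'}$ satisfies the moment condition, which we check using the moments of the Poisson distribution. We make the following exchanges.

* Exchange $\lfloor M_2/4D\rfloor$ groups from $\omega_2$ for mass $8D$ each. This mass is drawn from the measure of density $(\ell-y)/\pi$ on $[-b_1\epsilon,b_1\epsilon]$, whose total mass is $2M_2$. The moment is $O(b_1)$.
* Exchange $\lfloor M_1/4D\rfloor$ groups from $\omega_1$ for mass $8D$ each. This mass is drawn from the unused part of the measure of density $y/\pi$ on $[-b_0\epsilon,b_0\epsilon]$. The moment is $O(b_0/b)$.
* Group the steps of $\beta$ in decreasing order of size. Exchange a group with least size $r$ for mass $2D\min(c_1r/\epsilon,2\log\ell)$, drawn from the same source as in the previous item. The moment is $O(c_1)$, and the total gain is at least $P(\beta)-O(\log\ell)$.

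The density never exceeds $\ell/\pi$, so by Lemma 3.1 the current mass never exceeds $2\kappa\ell^{2/3}$. The second source has mass at least $3\kappa\ell^{2/3}$, so it is never exhausted.

Discard the remaining steps. We are left with a measure on $[-b\epsilon,b\epsilon]$, of mass at least $\|\omega\|+M_2+P(\beta)-O(\log\ell)$, whose polynomial takes a negative value. Lemma 3.5 completes the proof, provided that $c_1\le b_1/\pi$. ∎

## 4. Constructing negative values

Choose $f_0\in\mathcal L$, $t$ and $I$ so that (1.1) takes a negative value and $\ell|I|/\pi\ge m(\ell)-1$. Then $|I|\asymp\epsilon$, and $t\asymp1$ by Lemma 3.1. Remove from $I$, at the end farther from $0$, an interval of length $2\pi D/\ell$. Call the remaining interval $I'$ and its polynomial $\Phi'$.

We claim that $\min\Phi'\le-c\epsilon^D$ for some constant $c>0$. Otherwise $\Psi=(\Phi'+c\epsilon^D)/(1+c\epsilon^D)$ is a non-negative member of $\mathcal A$. By (3.3) and Lemma 3.3, restoring the removed interval turns $\Psi$ into a function which is $\gg\epsilon^D$, with a constant independent of $c$. For small $c$ this makes (1.1) positive, a contradiction. By (2.2) the claim persists, with a smaller $c$, when $f_0$ is replaced by $(f_0)_z$.

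Define $f(p)=f_0(p)$ for $p\le z$. Put $f(p)=1$ if $z<p\le x^{1/\ell^3}$ and $t\log p\in I'\pmod{2\pi}$, and put $f(p)=-1$ for all other $p$. This $f$ is represented by the restriction $\mu$ of $2\,du/u$ to
$$\{u\in[\ell^3,L/\ell^3]:\ tu\in I'\ (\mathrm{mod}\ 2\pi)\}.$$
The image $\omega$ of $\mu$ under $u\mapsto tu$ has density between $\ell/\pi-O(\log\ell)$ and $\ell/\pi$ on $I'$. Hence $\|\mu\|\ge m(\ell)-O(1)$, and $\Phi_\omega(\theta_0)\le-c\epsilon^D$ for some $\theta_0$.

Let $G=K_{f_z}*e^{*\mu}$ and $H=e^{\|\mu\|}$. For $|k|\le\log\ell$, the $k$-th coefficient of $\Phi_\omega$ is $\hat G(kt)/H$. For larger $|k|$ we have $\hat G(kt)\ll He^{-c(\log\ell)^2}$, because $\int(1-\cos k\phi)\,d\omega\gg\min(k^2,\ell^{2/3})$.

Take a smooth periodic $\psi\ge0$ of mean $1$, supported within $\epsilon^{D+1}$ of $\theta_0$, whose Fourier coefficients have absolute sum $\ell^{O(1)}$. Expanding $\psi$, we find that
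$$\int G(v)\psi(tv)\,dv\le-\tfrac12c\epsilon^DH.$$
So $N(G)\ge\ell^{-O(1)}e^{m(\ell)}$, and by Lemma 2.2 the same bound holds for $N(G_f)$.

By Rankin's trick, $G_f$ is $O(L^{-100})$ on $[L/2,\infty)$, both pointwise and in $L^1$. Now change $f(p)$ to $1$ at each prime $\sqrt x<p\le x$ for which $G_f(L-\log p)<0$. The new value of $\sum_{n\le x}f(n)/n$ is
$$G_f(L)-2\sum_{\sqrt x<p\le x}\frac{G_f^-(L-\log p)}p\le-\frac2L\big(N(G_f)-O(1)\big),$$
by (2.4) with $A=G_f^-$. When $f_0=\lambda$, the function constructed lies in $\mathcal F_1$. This proves the upper bounds in Theorem 1.

## 5. The lower bound for $\delta(x)$

By Lemmas 2.1 and 2.2 it suffices to prove that, for every admissible $\mu$,
$$N(K*e^{*\mu})\le\ell^{O(1)}e^{m(\ell)},\tag{5.1}$$
where $K=K_{f_z}$. For $f\in\mathcal F_0$ we may take $K=K_\lambda$, since $\nu_{f_z}$ is then positive and has mass $O(\ell^6)$.

Cut the line into *cells* $[jr_1,(j+1)r_1)$. An *$(\alpha,R)$-piece* is a function $0\le\chi\le1$, supported on an interval $[u_0,u_1]$ of length at most $R$, such that $\int\chi\ge\alpha R$ and
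$$\int_{u_0}^{u_0+s}\chi\ge\frac{\alpha s}2,\qquad\int_{u_1-s}^{u_1}\chi\ge\frac{\alpha s}2\qquad(1\le s\le u_1-u_0).$$

Any function $0\le\chi\le1$ on an interval of length $R$ made of cells is a sum of such pieces and a remainder of mean at most $2\alpha$. To see this, suppose that the mean exceeds $2\alpha$. Choose an interval made of cells which maximizes the integral of $\chi-\alpha$. The restriction of $\chi$ to this interval is a piece; remove it and repeat.

Let $\chi_1,\dots,\chi_n$ be $(\alpha,R)$-pieces with $\alpha\gg\epsilon$. Let $\rho$ be the convolution of the $\chi_i/\|\chi_i\|$, and let $[v_0,v_1]$ be the sum of their intervals. Given $Y\ge\exp(\ell^{1/4})$, call $v$ *central* if $v_0+R/Y\le v\le v_1-R/Y$.

The mass of $\rho$ within $2R/Y$ of $v_0$ or $v_1$ is at most $2(2/(\alpha Y))^n\le Y^{-n/2}$. So if $G$ is supported in $[0,R/Y]$ and $G*\rho(v)\ge0$ for all central $v$, then
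$$N(G*\rho)\le Y^{-n/2}N(G).\tag{5.2}$$

**Lemma 5.1.** *Given $A_0$, there is $A_1$ with the following property. Suppose that $R'\ge0$, $R\ge Y^3\max(1,R')$ and $\alpha\le\vartheta\le\frac12$. Suppose that $\int_J\chi_i\le\alpha|J|/\vartheta$ for all intervals $J$ with $|J|\ge R'$, and that*
$$A_1\vartheta^{-2}\log^2(e/\vartheta)\log\ell\le n\le\ell.$$
*For central $v$, the function $w\mapsto\rho(v-w)$ is a positive multiple of $e^{-\sigma w}q(w)$, where $|\sigma|\le Y^2/R$ and $q$ is a probability density. The function $\varphi(\xi)=\int q(w)e^{i\xi w}dw$ satisfies $|\varphi|\le e^{-2\mathfrak d_1^2}$, where $\mathfrak d_1\ge0$ is continuous, even and subadditive, with $\mathfrak d_1(0)=0$. For some $Z>0$ and $\xi_0\le Y^2/R$ we have:*

*(i) $\mathfrak d_1(\xi)^2\ge A_0\log\ell$ for $\xi_0\le|\xi|\le1/(YR')$, with no upper limit if $R'=0$;*

*(ii) $\frac1{2\pi}\int_{-\xi_0}^{\xi_0}\varphi\sim Z$, and $\int_{-\xi_0}^{\xi_0}e^{-\mathfrak d_1^2/8}\ll Z$ with an absolute constant;*

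*(iii) $\int_{\mathbb R}|\varphi|e^{\mathfrak d_1^2}\ll\ell Z$.*

*Proof.* For $|\sigma|\le Y\ell^2/R$, let $X_i$ be independent with densities $q_i$ proportional to $\chi_i(u)e^{-\sigma u}$. Put $S=\min(R,1/|\sigma|)$. Suppose that $\sigma\ge0$, the other case being symmetric, and translate each $u_0$ to $0$. By the definition of a piece,
$$q_i(u)\ll\frac{\chi_i(u)e^{-u/S}}{\alpha S}.\tag{5.3}$$
Thus $\mathbb E\sum X_i\ll nS/\alpha$, which is less than $R/Y$ when $\sigma=Y\ell^2/R$. By symmetry and continuity we may choose $\sigma$ so that $\mathbb E\sum X_i=v$. Let $q$ be the density of $v-\sum X_i$.

Let $\varphi_i$ be the characteristic function of $\mathbb EX_i-X_i$, and let $X_i'$ be an independent copy of $X_i$. Put
$$\mathfrak d_1(\xi)^2=\frac14\sum_i(1-|\varphi_i(\xi)|^2)=\frac12\sum_i\mathbb E\sin^2\Big(\frac{\xi(X_i-X_i')}2\Big).$$
This has the stated general properties.

Let $0<|\xi|\le1/(YR')$, and put $s=c\vartheta\min(S,1/|\xi|)$, so that $s\ge R'$. By (5.3), $X_i$ lies in a given union of intervals of length $s$, spaced $2\pi/|\xi|$ apart, with probability $\ll s(1+S|\xi|)/(\vartheta S)\ll c$. Taking $c$ small, we deduce that
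$$1-|\varphi_i(\xi)|^2\gg\vartheta^2\min(S^2\xi^2,1).\tag{5.4}$$
In particular the variance $V_i$ of $X_i$ satisfies $V_i\gg\vartheta^2S^2$.

Put $T=S\log(e/\vartheta)$. By (5.3), $\mathbb P(X_i>uS)\ll e^{-u}/\vartheta$. Hence $V_i\ll T^2$ and $\mathbb E|X_i-\mathbb EX_i|^3\ll TV_i$. With $\xi_0=c/T$ we therefore have
$$\log\varphi_i(\xi)=-\tfrac12V_i\xi^2(1+O(T|\xi|))\qquad(|\xi|\le\xi_0).$$
Let $V=\sum V_i$ and $Z=(2\pi V)^{-1/2}$. Since $V\xi_0^2\gg\log\ell$, this gives (ii), while (5.4) gives (i). Finally $|\varphi|e^{\mathfrak d_1^2}\ll|\varphi_1\varphi_2|$. By Plancherel's theorem and (5.3), $\int|\varphi_1\varphi_2|\ll1/(\alpha S)\ll\ell Z$. ∎

Let $R_0$ be a power of two with $\log R_0\asymp\ell^{1/2}$. Unless we say otherwise, $Y$ is now the least power of two exceeding $\exp(\ell^{1/4})$. The next result shows that a negative value forces a single period to appear.

**Proposition 5.2.** *Let $\mu$ be admissible and supported in $[0,U]$, where $R_0^2\le U=e^y\le L$. Suppose that $\|\mu\|\ge(\kappa-\eta_0/2)\ell^{2/3}$, and that $\beta$ has at most $2\ell$ steps. Put $G=K*\beta*e^{*\mu}$ and $G^\flat=G1_{[0,YU]}$. Let $\rho$ be as in Lemma 5.1, with $R=Y^5U$, $R'=R_0$ and $A_0$ a sufficiently large constant.*

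*If $G^\flat*\rho(v)<0$ for some central $v$, then for some $t\asymp1$ the image $\omega$ of $\mu$ under $u\mapsto tu$ satisfies the hypotheses of Proposition 3.6.*

*Proof.* Put $H=e^{\|\mu\|}$, and call a quantity *negligible* if it is $o(\ell^{-D}HZ)$. We have $\|G\|\ll H$, and $\|G-G^\flat\|\ll L^{-100}$ by (2.3). Also $q\ll\ell Z$, and $|\sigma|YU\le Y^{-2}$. Hence
$$\mathcal I:=\int Gq=\frac1{2\pi}\int\hat G(\xi)\varphi(\xi)\,d\xi$$
is at most a negligible quantity.

Put
$$\mathfrak d_2(\xi)^2=\int(1-\cos\xi u)\,d\mu(u),\qquad\mathfrak d^2=\mathfrak d_1^2+\mathfrak d_2^2.$$
Then $\mathfrak d$ is subadditive, and
$$|\hat G\varphi|\ll He^{-\mathfrak d^2}|\varphi|e^{\mathfrak d_1^2}\le He^{-\mathfrak d^2}.$$
By (iii), the contribution to $\mathcal I$ from outside the compact set $\Gamma=\{\mathfrak d^2\le(D+3)\log\ell\}$ is negligible.

Put $\xi_1=1/(YR_0)$, so that $\xi_0\le\xi_1/Y$. By (i), two points at which $\mathfrak d^2<\frac14A_0\log\ell$ are either less than $\xi_0$ apart or more than $\xi_1$ apart. Thus $\Gamma$ falls into *clusters*.

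Let $t'$ minimize $\mathfrak d$ on a cluster, and call $\mathfrak d(t')^2$ the *level* of that cluster. If $t'+\xi$ lies in the cluster then $\mathfrak d(\xi)\le2\mathfrak d(t'+\xi)$. So by (ii) the cluster contributes $O(HZe^{-\mathfrak d(t')^2/2})$ to $\mathcal I$.

*Counting the clusters.* Let $1\le s\le\ell^{1/2}$. We claim that a $\xi_1$-separated set on which $\mathfrak d^2\le s$ has $O(\sqrt s)$ elements.

Translate the set to $0=t_0<t_1<\dots<t_J$, so that $\mathfrak d(t_i)^2\le4s$, and put $k=\lfloor c\ell^{1/3}/\sqrt s\rfloor$. The $kJ$ points $\xi=jt_J+t_i$, with $0\le j<k$ and $1\le i\le J$, are $\xi_1$-separated and satisfy $\mathfrak d(\xi)^2\le\|\mu\|/4$. The mass of $\mu$ below $1/\xi_1$ is $O(\ell^{1/2})$, so
$$\int_{1/\xi_1}^L\cos(\xi u)\,d\mu\ge\tfrac12\|\mu\|$$
for each of them.

The mean value theorem of Montgomery and Vaughan [7] gives $\int_T^{2T}|\sum_\xi e^{i\xi u}|^2du\ll TkJ$ for $T\ge1/\xi_1$. Summing over $\xi$ and using Cauchy's inequality, we obtain $(kJ\|\mu\|)^2\ll\|\mu\|kJ\ell$. Hence $kJ\ll\ell^{1/3}$, which proves the claim.

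*Finding the period.* Let $\eta'$ correspond to $\eta_0$ in Lemma 3.1. By the claim, we may fix an absolute constant $A$ so that the clusters of level greater than $A$ contribute at most $\frac12\eta'HZ$ in absolute value. The cluster at $0$ contributes $(1+o(1))HZ$. So there are other clusters of level at most $A$, and there are $O(1)$ of them. Let $t_1,\dots,t_J$ now denote their positive minimizers.

For a large constant $k$, the $(k+1)^2$ points $j_1t_1+j_2t_i$ with $0\le j_1,j_2\le k$ have $\mathfrak d^2\le4k^2A$. By the claim, two of them lie within $\xi_0$ of each other. So each $t_i$ is within $O(\xi_0)$ of a rational multiple of $t_1$ of bounded height.

It follows that there are bounded positive integers $k_i$, with greatest common divisor $1$, such that $t_i/k_i=t_1/k_1+O(\xi_0)$. Choose bounded integers $j_i$ with $\sum j_ik_i=1$, and put $t=\sum j_it_i$. Then $\mathfrak d(t)\ll1$, $t>\xi_1$ and $|t_i-k_it|<\xi_0$.

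Let $\omega$ be the image of $\mu$, so that $\int(1-\cos\phi)\,d\omega\ll1$. Deleting the part of $\mu$ below $2\pi/t$ loses mass $O(\ell^{1/2})$, and leaves an image of density at most $y/\pi$. In particular $\Phi_\omega\in\mathcal A$.

Put $k^*=C\sqrt{\log\ell}$, with $C$ a large constant, and take $A_0$ large in terms of $A$ and $C$. For $|k|\le k^*$ we have $\mathfrak d(kt)^2\le\frac1{16}A_0\log\ell$. So (i) gives
$$\mathfrak d_1(kt+\xi)^2\ge\tfrac14A_0\log\ell\qquad(\xi_0\le|\xi|\le\xi_1).$$
Also $\hat G(kt+\xi)=\hat G(kt)+O(HY^{-2})$ for $|\xi|\le\xi_0$. Hence the intervals $[kt-\xi_0,kt+\xi_0]$ with $|k|\le k^*$ contribute to $\mathcal I$, up to a negligible error,
$$\sum_{|k|\le k^*}\frac{\hat G(kt)}{2\pi}\int\varphi(kt+\xi)\max\Big(0,1-\frac{|\xi|}{\xi_1}\Big)d\xi.$$
Let $F\ge0$ be the Fejér kernel corresponding to this weight; then $\int qF\sim Z$. As $\Phi_\omega\in\mathcal A$, the terms with $k^*<|k|\le\log\ell$ may be added with negligible error. The sum then becomes
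$$H\int(\Phi_\omega*\beta_t)(tw)\,q(w)F(w)\,dw\ \ge\ H\Big(\int qF\Big)\min\Phi_\omega*\beta_t.\tag{5.5}$$
Every cluster outside these intervals has level greater than $A$. Therefore $\min\Phi_\omega*\beta_t\le\eta'$. Lemma 3.1, applied after the deletion above, shows that $t\asymp1$. Thus nothing was in fact deleted, and $\omega$ satisfies the hypotheses of that lemma.

*There are no other clusters.* Let $\mu_*$ be the restriction of $2\,du/u$ to $\{u\in[\ell^3,L]:|tu|_{\mathbb T}\le a\epsilon\}$. On this set $\mu\le\mu_*$, so
$$\|\mu-\mu_*\|=\|\omega-\omega_*\|+o(\ell^{2/3}),\tag{5.6}$$
which is at most $\frac1{10}\|\mu_*\|$.

Let $\xi\in\Gamma$ be non-zero. The support of $\mu_*$ consists of intervals of length $\asymp\epsilon$. So the set where $|\xi u|_{\mathbb T}\le c\min(|\xi|\epsilon,1)$ carries at most half of $\mu_*$. Hence $\mathfrak d_2(\xi)^2\gg\min(\xi^2,\ell^{2/3})$, and $\xi\ll\sqrt{\log\ell}$.

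If $\xi$ were at distance at least $\xi_1$ from $t\mathbb Z$, then summing over those intervals would give
$$\hat\mu_*(\xi)=\frac{2a\epsilon}\pi\sum_{\ell^3\le2\pi j/t\le L}\frac{e^{-2\pi ij\xi/t}}j+o(\ell^{2/3})\ll\epsilon\log(1/\xi_1)+o(\ell^{2/3})=o(\ell^{2/3}).$$
By (5.6) this would force $\mathfrak d_2(\xi)^2\gg\ell^{2/3}$, which is false. So $\xi$ lies within $\xi_1$, and hence within $\xi_0$, of some $kt$ with $|k|\le k^*$.

Thus $\mathcal I$ equals the left side of (5.5) up to a negligible error, and $\min\Phi_\omega*\beta_t\le\ell^{-D}$. ∎

*Proof of (5.1).* Put $c_2=\min(c_1,\eta_0)/100$ and $\alpha=c_2\epsilon$. Let $A_2$ be a large constant, and let $U_0$ be the power of two in $[L,2L)$. For $j\ge1$ put
$$\Lambda_j=\lceil A_2j^{1/2}\ell^{1/3}\log\ell\rceil,\qquad U_j=2^{-\Lambda_j}U_{j-1}=e^{y_j},\qquad\alpha_j=j^{1/6}\epsilon.$$
Let $J$ be the last index with $U_J\ge R_0^2$. Then $J\le\ell^{4/9}$ and $\mu([0,U_J])=o(\ell^{2/3})$. Call $[U_j,U_{j-1})$ the $j$-th *block*. On each $[2^i,2^{i+1})$ write $d\mu=2^{1-i}\chi(u)\,du$, where $0\le\chi\le1$.

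We first remove the places where $\mu$ is too dense. Cut the $j$-th block, for $j\le J$, into intervals of length $R_0$. In each of these, restrict $\chi$ to the cells on which its mean is at least $\alpha_j$, and extract $(\alpha_j,R_0)$-pieces as above. These pieces form the *heavy* part of $\mu$, which consists of whole cells. The rest is the *light* part $\mu_0$. In the $j$-th block its function $\chi$ has mean at most $3\alpha_j$ on each of the intervals of length $R_0$, and hence at most $9\alpha_j$ on any interval of length at least $R_0$.

Write the heavy part as $\mu'+\mu''$, where $\mu'$ comes from the blocks with $j\le(\log\ell)^{18}$. Then $\|\mu'\|\le\ell^{1/2}$, and the pieces of $\mu''$ are $(\epsilon(\log\ell)^3,R_0)$-pieces.

Apply Lemma 5.1 to any $n_1=\lceil\ell^{2/3}/(\log\ell)^2\rceil$ pieces of $\mu''$, with $\vartheta=\epsilon(\log\ell)^3$, $R'=0$, $A_0=2$ and $Y=R_0^{1/3}$. By Fourier inversion, $e^{-\sigma w}q(w)\sim Z$ uniformly for $0\le w\le\ell^5$. Hence $(K1_{[0,\ell^5]})*\rho>0$ at all central points. By (5.2) and (2.3), $N(K*\rho)\ll L^{-100}$.

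In the expansion of $e^{*\mu'}*e^{*\mu''}$ we may therefore discard the terms with at least $n_1$ factors $\mu''$. Trivially we may also discard those with more than $\ell$ factors $\mu'$. The remaining terms have total mass $\exp(o(\ell^{2/3}))$.

Consider a heavy cell on which $\chi$ has mean $\bar\chi$. Pairing the quantiles $s$ and $s+\frac12$ writes $\mu$ on this cell as a mixture of steps with sizes in $[r_1\bar\chi/2,r_1]$. If each step is weighted by $e^{-P}$, the heavy part has total weight
$$\ll\sum_j\Lambda_j\big(\epsilon e^{-cj^{1/6}}+\ell^{-2}\big)\ll\log\ell.$$
We conclude that
$$N(K*e^{*\mu})\le\int N(K*\beta*e^{*\mu_0})\,d\varpi(\beta)+1,\tag{5.7}$$
where $\varpi$ is a positive measure on convolutions of at most $2\ell$ steps, satisfying
$$\int d\varpi\le\exp(o(\ell^{2/3})),\qquad\int e^{-P(\beta)}d\varpi\le\ell^{O(1)}.\tag{5.8}$$

Now fix $\beta$. Let $\mu_j$ be the restriction of $\mu_0$ to $[0,U_j]$, and put $G_j=K*\beta*e^{*\mu_j}$ and $N_j=N(G_j)$. The light mass in the $j$-th block is at most $6\alpha_j\Lambda_j$.

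Cut the part of this block above $R=Y^5U_j$ into intervals of length $R$, and extract $(\alpha,R)$-pieces from the light part. The remainder, together with the part of the block below $R$, has mass at most $5\alpha\Lambda_j$. Let $M\le6\alpha_j\Lambda_j$ be the total mass of the pieces.

Lemma 5.1 applies to any $n_j$ of these pieces, with $\vartheta=\alpha/(9\alpha_j)$ and some $n_j\asymp j^{1/3}\log^2(2j)\log\ell$. If $A_2$ is large enough then
$$\sum_{n<n_j}\frac{M^n}{n!}\le\vartheta^{-n_j}e^{\vartheta M}\le e^{2\alpha\Lambda_j}.$$
Also $e^MY^{-n_j/2}\le1$, since $j\le\ell^{4/9}$.

Call $j$ *terminal* if either

(a) $\|\mu_j\|<(\kappa-\eta_0/2)\ell^{2/3}$; or

(b) condition (a) fails, and $G_j^\flat*\rho(v)<0$ for some choice of $n_j$ pieces and some central $v$.

The index $J$ is terminal. If $j$ is not terminal, expand the exponential of the pieces, and apply (5.2) to the terms with at least $n_j$ factors. This gives
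$$N_{j-1}\le e^{5\alpha\Lambda_j}\big(e^{2\alpha\Lambda_j}+1\big)N_j+L^{-90}\le e^{8\alpha\Lambda_j}N_j+L^{-90}.\tag{5.9}$$

Let $j$ be the first terminal index. Trivially $N_{j-1}\ll\exp(\|\mu_j\|+6\alpha_j\Lambda_j)$. We have
$$\sum_{i\le j}\Lambda_i\le2(\ell-y_j),\qquad\alpha_j\Lambda_j\ll j^{2/3}\log\ell,\qquad\epsilon(\ell-y_j)\gg j^{3/2}\log\ell.$$
So (5.9) yields
$$N_0\le\ell^{O(1)}\exp\Big(\|\mu_j\|+\tfrac14\min(c_1,\eta_0)\,\epsilon(\ell-y_j)\Big).\tag{5.10}$$
In case (b) we bound $\|\mu_j\|$ by Propositions 5.2 and 3.6. In the two cases we obtain, respectively,
$$N_0\le\ell^{O(1)}\exp\big((\kappa-\eta_0/4)\ell^{2/3}\big),\qquad N_0\le\ell^{O(1)}\exp\Big(m(\ell)-P(\beta)-\tfrac34c_1\epsilon(\ell-y_j)\Big).\tag{5.11}$$
Insert these in (5.7), and use (5.8) together with $m(\ell)\sim\kappa\ell^{2/3}$. This proves (5.1), and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

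Let $\mu$ represent $f$. By Lemmas 2.1 and 2.2,
$$N(K*e^{*\mu})\ge\exp\big((\kappa-o(1))\ell^{2/3}\big).$$
Fix a small $\eta>0$, and let $J'$ be the last index with $y_{J'}\ge(1-\eta)\ell$. Then $y_{J'}\sim(1-\eta)\ell$.

First apply the argument of §5 to the restriction $\tilde\mu$ of $\mu$ to $[0,U_{J'}]$. The blocks with $j\le J'$ are empty, so case (b) does not occur for them. Thus (5.11) gives
$$N(K*e^{*\tilde\mu})\le\exp\big((\kappa-\tfrac34c_1\eta+o(1))\ell^{2/3}\big).\tag{6.1}$$

Next apply the argument to $\mu$ itself, but remove heavy parts only from the blocks with $j\le J'$. By (5.7) and (5.8), some $\beta$ has $N_0\ge\exp((\kappa-o(1))\ell^{2/3})$. If no $j\le J'$ were terminal, then (5.9) and (6.1) would contradict this, because $16c_2<\frac34c_1$.

So the first terminal index satisfies $j\le J'$, and (5.10) gives $\|\mu_j\|\ge(\kappa-\eta)\ell^{2/3}$. We are therefore in case (b). Proposition 5.2 provides $t\asymp1$ for which the image $\omega$ of $\mu_j$ satisfies $\min\Phi_\omega\le\ell^{-D}$. By Lemma 3.1 and (5.6),
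$$\|\mu_j-\mu_*\|\ll\sqrt\eta\,\ell^{2/3}.$$

Now $\mu_j$ agrees with $\mu$ on $[0,U_{J'}]$, and $\mu_*$ represents $g$. With $X=\exp(U_{J'})$ we conclude that
$$\sum_{p\le X}\frac{|f(p)-g(p)|}p\ll\sqrt\eta\,\ell^{2/3}+\log\ell.$$
Letting $\eta$ tend to $0$ sufficiently slowly proves Theorem 3. ∎
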